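\documentclass{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\eps}{\varepsilon}

\title[Finite crystallization for smooth potentials]{Finite crystallization in two dimensions for smooth pair potentials, and its failure for flat wells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Heitmann-Radin crystallization theorem to particles with elastic bonds. If a short-range pair potential has its minimum $-1$ at $r=1$ and lies above a sufficiently stiff truncated harmonic well, then for every $N$ its $N$-particle minimizers are exactly those of the sticky disc. In particular they are subsets of the triangular lattice. The required stiffness does not depend on $N$, and neither a hard core nor a corner at the minimum is needed. The proof bounds the discrete curvature of the bond graph in a transport norm. We also show that a narrow well alone is not enough. There are smooth, arbitrarily narrow wells with a unique minimum which do not crystallize for any large $N$, and whose surface energy falls from the hexagonal value $\sqrt{12N}$ to at most the circular value $(2\pi\sqrt3\,N)^{1/2}$, to leading order. Finally, for the untruncated Lennard-Jones $(p,2p)$ potential we determine the surface energy as $p\to\infty$, uniformly in $N$.
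\end{abstract}

\maketitle

\section{Introduction}
The bonds of a real crystal can be stretched and compressed, at a cost which is quadratic in the strain. A large cluster can accumulate many cheap strains into a large change of shape. This paper asks whether that freedom can destroy crystalline order in the ground state.

We consider configurations $X=\{x_1,..,x_N\}\subset\R^2$ with energy
\begin{equation}\label{energy}
 \calE_V(X)=\sum_{i<j}V(|x_i-x_j|).
\end{equation}
Let $\calL$ be the triangular lattice of unit spacing, and put
\[
 g(N)=\sqrt{12N-3},\qquad H(N)=3N-\lceil g(N)\rceil .
\]
Harborth \cite{Harborth} proved that $H(N)$ is the largest number of unit distances among $N$ points with mutual distances $\ge1$. Heitmann and Radin \cite{HR} proved that every extremal configuration is congruent to a subset of $\calL$. These configurations are the minimizers for the sticky disc potential $V_{HR}$, which equals $+\infty$, $-1$, $0$ for $r<1$, $r=1$, $r>1$. De Luca and Friesecke \cite{DF} gave a new proof, based on discrete curvature and the decomposition
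\begin{equation}\label{decomp}
 -\sharp\,\mbox{bonds}=-3N+P+\mu+3\chi .
\end{equation}
Here $P$ is the combinatorial perimeter of the bond graph, $\chi$ its Euler characteristic, and the defect measure $\mu$ counts the edges needed to triangulate it. They point out that their pointwise curvature bound fails for soft potentials, and leave that case open even at short range. Crystallization for every $N$ had been put forward as the expected behaviour of deep and narrow wells by Au Yeung, Friesecke and Schmidt \cite{AFS}.

The closest earlier results are of two kinds. Radin \cite{Radin} proved crystallization for every $N$ for a hard core followed by an affine ramp of width $1/24$, and Del Nin and De Luca \cite{DD} extended this to all widths below $1/(2\sin\frac\pi7)-1$. There the cost of a strain is \emph{linear}, and pays for the resulting angle deficit particle by particle. No potential which is differentiable at its minimum has this property. Theil \cite{Theil} allows smooth wells and long-range tails, but for free clusters his theorem identifies the limiting energy per particle and not the minimizers.

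Our main result, Theorem \ref{T:main}, concerns potentials lying above the truncated harmonic well
\begin{equation}\label{Vk}
 V_k(r)=\begin{cases}-1+k(r-1)^2,& r\le 1+k^{-1/2},\\ 0,& r>1+k^{-1/2}.\end{cases}
\end{equation}
\emph{There is an absolute constant $k$ such that, if $V\ge V_k$, $V(1)=-1$ and $V=0$ on $[\sqrt3,\infty)$, then $\calE_V$ and $\calE_{V_{HR}}$ have the same minimizers for every $N$.} An example is the Lennard-Jones potential $V_{p,2p}(r)=r^{-2p}-2r^{-p}$ with $p$ large, smoothly cut off between $r=1$ and $r=1+\frac12k^{-1/2}$.

The proof does not remove boundary layers. Its steps are
\[
 \mbox{strain}\longrightarrow\mbox{transport of curvature}\longrightarrow\mbox{orientation}\longrightarrow\mbox{isoperimetry}.
\]
If all triangles of the bond graph are declared equilateral, curvature appears at the defects only. We show that it can be cancelled, or carried to the boundary, at a cost of order $\sqrt{\mu Q}+Q$, where $Q$ is the sum of the squared strains. The size of the cluster does not enter. This leads to the inequality
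\begin{equation}\label{intro:iso}
 \sqrt{6\,\sharp\,\mbox{triangles}}\le P+0.9\,\mu+C_0Q
\end{equation}
(Theorem \ref{T:iso}), whose point is that the coefficient of $\mu$ is smaller than in \eqref{decomp}. The idea of combining a dominant lattice component with isoperimetric inequalities is taken from the work of Lavoll\'ee and Swanepoel \cite{LS} on matchstick graphs, where there is no strain.

One would like to drop the quadratic lower bound and assume only a narrow well with a unique minimum, as in hypotheses (H1)--(H3) of \cite{AFS}. \emph{This stronger statement is false} (Theorem \ref{T:flat}). Arbitrarily small strains permit twin boundaries along which almost no bond is broken, and these allow a cluster to become round.

Long-range tails are treated here only at the level of energies: in Theorem \ref{T:LJ} we combine our result with Theil's to find the surface energy of steep Lennard-Jones clusters.

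Throughout, $C$ denotes absolute constants which may change from line to line.

\section{Discrete differential geometry of strained configurations}\label{S:geo}
\subsection{Near-unit graphs}
Fix $\eps=10^{-3}$. A \emph{near-unit graph} $G=(X,E)$ consists of a finite set $X\subset\R^2$ with mutual distances $\ge1-\eps$ and some straight edges of length $\le1+\eps$. Not every close pair has to be an edge. Edges do not cross, since $1+\eps<\sqrt2(1-\eps)$. We put
\[
 s_e=|e|-1,\qquad Q=\sum_{e\in E}s_e^2 .
\]
In this section and the next, $G$ is $2$-connected, so that all faces are bounded by simple cycles. The outer cycle has vertex set $\partial X$, consists of $P$ \emph{boundary edges}, and encloses an open polygon $\Omega$. A bounded face is called a \emph{cell} if it is a triangle and a \emph{hole} otherwise. Let $F$ be the number of cells, and let $\mu$ be the sum over all holes of the number of sides minus $3$. There are at most $\mu$ holes, and together they have at most $4\mu$ sides. We abbreviate
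\[
 M=\sqrt{\mu Q}+Q\quad\mbox{if }\mu\ge1,\qquad M=0\quad\mbox{if }\mu=0 .
\]

\subsection{Triangulation and curvature}
Extend $X$ to a maximal subset of the plane with mutual distances $\ge1-\eps$, and let $\calD$ be a Delaunay triangulation of this set. Its triangles have circumradius $\le1-\eps$, and hence sides in $[1-\eps,2]$ and angles $\ge\pi/6$. The closed disc having an edge of $G$ as diameter contains no third vertex, since each of its points is within $(1+\eps)/\sqrt2$ of an endpoint. So every edge of $G$ is an edge of $\calD$. Every cell is covered by three such discs, and is therefore a triangle of $\calD$. The other triangles of $\calD$ in $\overline\Omega$ subdivide the holes and are called \emph{fillers}. An \emph{inner edge} is an edge shared by two triangles of $\calD$ in $\overline\Omega$.

For a vertex $x\in\Omega$ of $\calD$ we define the curvature
\[
 K(x)=\sum_{\text{cells }T\ni x}\Bigl(\alpha_{T,x}-\frac\pi3\Bigr),
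\]
where $\alpha_{T,x}$ is the angle of $T$ at $x$. This is the angle deficit which arises when the cells are made equilateral and the fillers are left unchanged. A vertex surrounded by cells lies on exactly six of them, and so has $K=0$. Thus $K$ is supported on the set $Z$ of points of $X\setminus\partial X$ which lie on a hole, and $\sharp Z\le4\mu$.

\subsection{An interpolation lemma}
We use a variant of Whitney's extension in which the number of discs that matter is linear in the number of points. Counts of this kind are familiar from well-separated pair decompositions \cite{CK}.

\begin{lemma}\label{L:interp}
Let $f\ge0$ be $1$-Lipschitz on $\R^2$ and vanish on $\partial X$. There is a smooth $\psi:\R^2\to\R$ which equals $f(z)$ in a neighbourhood of each $z\in Z\cup\partial X$ and satisfies
\[
 |\nabla\psi|\le C,\qquad \sum_{\text{\rm cells }T}\max_T|D^2\psi|^2\le C\,\sharp Z .
\]
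\end{lemma}
\begin{proof}
Let $Y=Z\cup\partial X$. Take a Whitney cover of $\R^2\setminus Y$ by open discs $B_j=B(w_j,d_j/10)$, $d_j=\operatorname{dist}(w_j,Y)$, with bounded overlap, and a subordinate partition of unity with $|\nabla\varphi_j|\le C/d_j$, $|D^2\varphi_j|\le C/d_j^2$. Set
\[
 Y_j=Y\cap B(w_j,4d_j),\qquad c_j=\min_{Y_j}f,\qquad \psi=\sum_jc_j\varphi_j .
\]
If $w_j$ is close enough to $z\in Y$ then $Y_j=\{z\}$. So $\psi=f(z)$ near $z$, and $\psi$ extends smoothly to $Y$. If $B_i$ meets $B_j$ then $d_i\le\frac{11}9d_j$ and $|c_i-c_j|\le Cd_j$. Hence $|\nabla\psi|\le C$ and $|D^2\psi|\le C/d_j$ on $B_j$.

Call $j$ \emph{active} if $B_j$ meets some $B_i$ with $c_i<c_j$. Outside the active discs, $\psi$ is locally constant. To count these discs, enumerate $Z$ so that $z_m$ is a point of $Z$ farthest from $\partial X\cup\{z_1,..,z_{m-1}\}$, and call this distance $\rho_m$. The $\rho_m$ are nonincreasing and $\ge1-\eps$. For each $d>0$, every point of $Y$ is at distance $<d$ from the set $S_d=\partial X\cup\{z_m:\rho_m\ge d\}$.

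Let $j$ be active, with $i$ as above. Since $c_j>0$, the set $Y_j$ misses $\partial X$. There is a point of $Y$ at distance $d_j$ from $w_j$. There is also a point in $Y_i\setminus Y_j$, and its distance from $w_j$ lies in $[4d_j,6d_j]$. So we can find $y,y'\in S_{d_j}$ with
\[
 |y-w_j|<2d_j,\qquad 3d_j<|y'-w_j|<7d_j .
\]
Here $y\neq y'$, and $y\notin\partial X$ because $y\in Y_j$. Regard the points of $\partial X$ as preceding all $z_m$. The later of $y,y'$ is then a point $z_m$ with
\[
 d_j\le\rho_m\le9d_j,\qquad |z_m-w_j|\le7d_j .
\]
By bounded overlap, a given $m$ arises in this way from at most $C$ indices $j$. So there are at most $C\sharp Z$ active discs. Each has $d_j\ge1/10$, meets at most $Cd_j^2$ cells, and contributes at most $C$ to the sum.
\end{proof}

\subsection{Transport of curvature}
The next estimate takes the place of the pointwise curvature bound of \cite{DF}.

\begin{proposition}\label{P:curv}
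If $f$ is $1$-Lipschitz on $\R^2$ and vanishes on $\partial X$, then $\bigl|\sum_{x\in Z}f(x)K(x)\bigr|\le CM$.
\end{proposition}
\begin{proof}
We may assume $\mu\ge1$ and, after splitting $f$ into its positive and negative parts, $f\ge0$. Take $\psi$ from Lemma \ref{L:interp}. Since $\psi=0$ on $\partial X$ and $K=0$ off $Z$,
\begin{equation}\label{resum}
 \sum_{x\in Z}f(x)K(x)=\sum_{\text{cells }T}\ \sum_{x\text{ vertex of }T}\psi(x)\Bigl(\alpha_{T,x}-\frac\pi3\Bigr).
\end{equation}
For a cell $T$ let $s_T=\sum_{e\subset T}|s_e|$ and $m_T=\max_T|D^2\psi|$, and let $\nu_{T,e}$ be the outer unit normal on the side $e$. Lengthening one side of a unit equilateral triangle by $s$ changes, to first order, the opposite angle by $2s/\sqrt3$ and the other two by $-s/\sqrt3$. Therefore
\[
 \sum_x\Bigl(\alpha_{T,x}-\frac\pi3\Bigr)=0,\qquad
 \sum_x\Bigl(\alpha_{T,x}-\frac\pi3\Bigr)x=-\sum_{e\subset T}s_e\nu_{T,e}+O(s_T^2).
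\]
By Taylor expansion, the contribution of $T$ to \eqref{resum} is
\[
 -\sum_{e\subset T}s_e\,\nu_{T,e}\cdot\nabla\psi(x_e)+O(s_T^2+m_Ts_T),
\]
where $x_e$ is the midpoint of $e$. If $e$ is shared by two cells, its two terms cancel. Any other side $e$ of $T$ has its endpoints in $Z\cup\partial X$, where $\nabla\psi=0$, and so $|\nabla\psi(x_e)|\le m_T$. Hence \eqref{resum} is bounded in modulus by $C\sum_T(s_T^2+m_Ts_T)\le C(Q+\sqrt{\mu Q})$.
\end{proof}

\subsection{Orientation}
A \emph{frame} on a cell $T$ is an orientation-preserving linear map $A_T$ taking $T$ to a unit equilateral triangle. A frame on a filler is a rotation. In both cases $A_T$ is unique up to composition with a rotation. For a cell, the sides of $A_TT$ have a common direction $\omega_T\in\R/\frac\pi3\Z$. Below, an oriented edge is identified with its edge vector.

\begin{lemma}\label{L:frames}
The frames can be chosen so that
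\begin{equation}\label{frames}
 \sum_{\text{\rm inner edges }e=T\cap T'}|A_Te-A_{T'}e|\le CM,\qquad
 \sum_{\text{\rm adjacent cells }T,T'}\operatorname{dist}(\omega_T,\omega_{T'})\le CM .
\end{equation}
\end{lemma}
\begin{proof}
Consider antisymmetric real functions $J$ on the oriented inner edges such that $\sum_yJ(x,y)=K(x)$ at every vertex $x\in\Omega$. By linear programming duality, the least value of $\sum_e|J(e)|$ equals the maximum of $\sum fK$ over functions $f$ on the vertices in $\overline\Omega$ which vanish on $\partial X$ and change by at most $1$ along each edge. Extended by zero and interpolated affinely on $\calD$, such an $f$ is $C$-Lipschitz on $\R^2$. So Proposition \ref{P:curv} provides a $J$ with $\sum_e|J(e)|\le CM$.

Start from arbitrary frames. For an oriented inner edge $e$ with $T$ on its left and $T'$ on its right, let $\gamma(e)=\arg A_Te-\arg A_{T'}e\in\R/2\pi\Z$. The sum of $\gamma$ over the edges leaving $x\in\Omega$ is minus the sum of the angles of the image triangles at $x$. This equals $K(x)$ modulo $2\pi$. Since $\Omega$ is simply connected, $\gamma-J$ thus sums to zero modulo $2\pi$ along every cycle of the dual graph. We can therefore rotate the frames so that $\gamma=J$ modulo $2\pi$.

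The second bound in \eqref{frames} is now immediate. For the first, note that $|A_Te|=|A_{T'}e|\le2$ unless $e$ separates a cell from a filler. In that case the lengths differ by $|s_e|$. There are at most $4\mu$ such edges, and these differences add up to at most $2\sqrt{\mu Q}$.
\end{proof}

\section{An isoperimetric inequality for bond graphs}
A \emph{hexagonal norm} is a norm whose unit ball is a regular hexagon inscribed in the unit circle. The isoperimetric inequality in normed planes \cite{Busemann} says that a simple closed polygon of length $\ell$ in such a norm encloses an area of at most $\frac{\sqrt3}{24}\ell^2$. The same bound holds for the signed area of any closed polygon, as one sees by perturbing it and splitting it into simple loops.

\begin{lemma}\label{L:wulff}
Choose frames as in Lemma \ref{L:frames} and any hexagonal norm $\|\cdot\|$. Let $\ell=\sum_e\|A_{T(e)}e\|$, where $e$ runs over the boundary edges and $T(e)$ is the cell or filler containing $e$. Then
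\[
 6F\le(\ell+CM)^2+CMP .
\]
\end{lemma}
\begin{proof}
Let $A$ be the matrix field on $\Omega$ equal to $A_T$ on $T$. We correct $A$ to a gradient by changing only its second column. Choose coordinates in which no edge in $\overline\Omega$ is horizontal. Orient each inner edge $e$ upwards, let $h_e>0$ be its height, and let $j_e=A_Te-A_{T'}e$ with $T$ on the left and $T'$ on the right. Let $S_e$ be the union of the horizontal segments which start on $e$ and run to the right until they first meet $\partial\Omega$. Let $B$ be the matrix field with first column zero and second column $\sum_eh_e^{-1}j_e\mathbf 1_{S_e}$.

Inside $\Omega$, the boundary of $S_e$ consists of $e$ and horizontal segments. The term of $B$ belonging to $e$ cancels the tangential jump of $A$ across $e$, and has no tangential jump across horizontal segments. So $A+B$ is curl-free, and $A+B=\nabla u$ for a continuous piecewise affine map $u:\overline\Omega\to\R^2$.

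The right-hand ends of $S_e$ have total height $h_e$. Hence the closed polygon $u(\partial\Omega)$ has hexagonal length at most $\ell+C\sum_e|j_e|\le\ell+CM$. Moreover $\int_\Omega|B|\le\operatorname{diam}\Omega\,\sum_e|j_e|\le CMP$. As the determinant is linear in the second column, the signed area of $u(\partial\Omega)$ is
\[
 \int_\Omega\det(A+B)\ge\int_\Omega\det A-C\int_\Omega|B|\ge\frac{\sqrt3}4F-CMP .
\]
The isoperimetric inequality gives the claim.
\end{proof}

We also need the euclidean isoperimetric inequality. For a set $\calC$ of cells, let $p(\calC)$ be the number of edges belonging to exactly one cell of $\calC$. Cells have area $\ge\frac{\sqrt3}4(1-\eps)^2$, and $\frac{1+\eps}{1-\eps}\bigl(\frac6{\pi\sqrt3}\bigr)^{1/2}<1.053$. Thus
\begin{equation}\label{euclid}
 \sqrt{6\,\sharp\calC}\le1.053\,p(\calC),\qquad \sqrt{6F}\le1.053\,P .
\end{equation}

\begin{theorem}\label{T:iso} (Isoperimetry with strain and defects)
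There is an absolute constant $C_0$ such that every $2$-connected near-unit graph satisfies
\begin{equation}\label{iso}
 \sqrt{6F}\le P+0.9\,\mu+C_0Q .
\end{equation}
If $\mu=0$, then $\sqrt{6F}\le P$.
\end{theorem}
\begin{proof}
If $\mu=0$ then $M=0$ and all $\omega_T$ agree. Lemma \ref{L:wulff}, with the hexagon aligned to this direction, gives $6F\le P^2$.

Now let $G$ be a counterexample to \eqref{iso} with as few edges as possible. None of the constants $C$ below depends on $C_0$. By \eqref{euclid} we have $0.9\mu<0.053P$, so
\begin{equation}\label{musmall}
 \mu\le0.06\,P .
\end{equation}

{\bf Step 1: The largest grain carries most of the boundary.} Partition the cells into three possibly empty classes $\calC_0,\calC_1,\calC_2$, of which $\calC_0$ is a largest one. Let $n$ be the number of edges between cells of different classes. We claim that
\begin{equation}\label{trace}
 \sharp\{\mbox{boundary edges not on a cell of }\calC_0\}\le5.5\,\mu+4n .
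\end{equation}
We may assume that the left side is positive. Split $\calC_0$ into components, connecting cells through shared edges. The sides of the cells of one component form a $2$-connected near-unit graph $G'$. It has fewer edges than $G$, and so satisfies \eqref{iso}. An edge on the outer face or on a hole of $G'$ has a cell of the component on its other side, and is counted in $p(\calC_0)$. Hence $P(G')+\mu(G')$ is at most the number of edges of $G'$ counted in $p(\calC_0)$. Different components share no edge. Summing over them and using subadditivity of the square root gives
\[
 y_0\le p(\calC_0)+C_0Q,\qquad\mbox{where } y_i=\sqrt{6\,\sharp\calC_i}.
\]
Put $a=p(\calC_1)+p(\calC_2)$. For $0\le x\le y$ one has $\sqrt{y^2+x^2}\le y+(\sqrt2-1)x$. Using this twice, and then \eqref{euclid}, we get
\[
 \sqrt{6F}\le y_0+(\sqrt2-1)(y_1+y_2)\le p(\calC_0)+0.4362\,a+C_0Q .
\]
Let $b$ be the number of boundary edges which lie on holes. Then $P-b$ edges separate a cell from the exterior, and at most $4\mu-b$ separate a cell from a hole. So
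\[
 p(\calC_0)+a\le P+4\mu+2n-2b .
\]
Since $G$ violates \eqref{iso}, the last two inequalities imply $0.5638\,a+2b\le3.1\,\mu+2n$. Hence $a+b\le5.5\mu+4n$, and \eqref{trace} follows.

{\bf Step 2: Choice of the hexagon.} Take frames as in Lemma \ref{L:frames}. For each pair of adjacent cells, join $\omega_T$ to $\omega_{T'}$ by a shortest closed arc in $\R/\frac\pi3\Z$. Let $n(\theta)$ be the number of arcs containing $\theta$. By \eqref{frames}, the integral of $n$ over one period is at most $CM$. Choose $\theta_0$, different from all $\omega_T$, with $n(\theta_0)\le CM$, and represent each $\omega_T$ by a real number in $(\theta_0,\theta_0+\frac\pi3)$. Let $\omega_*$ be a median of the numbers $\omega_{T(e)}$, where $e$ runs over the boundary edges on cells. Such edges exist, because $4\mu<P$.

For $0<t<0.156$, divide the cells into three classes according to whether $\omega_T$ lies below, in, or above $[\omega_*-t,\omega_*+t]$. At most
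\[
 n_t=n(\theta_0)+n(\omega_*-t)+n(\omega_*+t)
\]
edges separate different classes, and $\int_0^{0.156}n_t\,dt\le CM$. Let $q(t)$ be the number of boundary edges not on a cell of the middle class. If the middle class is a largest one, \eqref{trace} gives $q(t)\le5.5\mu+4n_t$. Otherwise a largest class carries at most $P/2$ boundary edges. Then \eqref{trace} and \eqref{musmall} give $P/2\le0.33P+4n_t$, whence $q(t)\le P\le24n_t$. In both cases
\[
 q(t)\le5.5\,\mu+24\,n_t .
\]

{\bf Step 3: Conclusion.} Use the hexagonal norm whose unit ball has a vertex in direction $\omega_*$. The norm of a vector is at most $2/\sqrt3$ times its euclidean length. So a boundary edge on a hole contributes at most $1.156$ to $\ell$, and one on a cell $T$ contributes at most $1+\min\{|\omega_T-\omega_*|,\,0.156\}$. Therefore
\[
 \ell\le P+\int_0^{0.156}q(t)\,dt\le P+0.858\,\mu+CM .
\]
Lemma \ref{L:wulff} and Young's inequality now yield
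\[
 \sqrt{6F}\le P+0.858\,\mu+C\bigl(\sqrt{\mu Q}+Q\bigr)\le P+0.9\,\mu+CQ .
\]
This is a contradiction once $C_0$ is at least the last constant.
\end{proof}

\section{Crystallization for soft potentials}
We first show that every bond in excess of Harborth's number costs a fixed amount of squared strain, however large the cluster is.

\begin{proposition}\label{P:harborth}
There is an absolute constant $C_1$ with the following property. If $(X,E)$ is a near-unit graph on $N$ vertices, not necessarily connected, in which all pairs at distance $\le1$ are edges, then
\[
 \sharp E\le H(N)+C_1Q .
\]
\end{proposition}
\begin{proof}
With $D=3N-\sharp E$, the claim reads $\lceil g(N)\rceil\le D+C_1Q$. We have
\[
 g(N_1+N_2)\le g(N_1)+g(N_2),\qquad g(N_1+N_2-1)\le g(N_1)+g(N_2)-3,
\]
the first by squaring and the second by concavity and $g(1)=3$. Both inequalities persist for $\lceil g\rceil$. When a graph is split into two disjoint parts, or at a cut vertex, $D$ obeys the corresponding identities and $Q$ is additive. It therefore suffices to treat connected graphs with $N\le1300$ and $2$-connected graphs with $N>1300$. We may assume that $\Delta=\lceil g(N)\rceil-D\ge1$.

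In the first case $Q$ is bounded below by a positive absolute constant. Otherwise compactness would give a configuration with mutual distances $\ge1$ and more than $H(N)$ unit distances, contrary to \cite{Harborth}. Since $\Delta$ is bounded, the claim follows.

In the second case write $g=g(N)$, so that $g-3\ge120$ and $D<g$. By Euler's formula, $D=P+\mu+3$ (this is \eqref{decomp}) and there are $2N-D+1$ bounded faces. Hence
\[
 6F\ge g^2+9-6D-6\mu>(g-3)^2-6\mu ,
\]
which implies $\sqrt{6F}>g-3-\mu/20$. If $\mu=0$, Theorem \ref{T:iso} gives $D-3=P>g-3$, a contradiction. So $\mu\ge1$, and \eqref{iso} gives
\[
 C_0Q\ge g-D+\frac\mu{20}\ge\Delta-1+\frac1{20}\ge\frac\Delta{20}.\qedhere
\]
\end{proof}

\begin{theorem}\label{T:main} (Finite crystallization)
There is an absolute constant $k$ with the following property. Let $V:(0,\infty)\to\R\cup\{+\infty\}$ satisfy $V\ge V_k$, $V(1)=-1$, and $V(r)=0$ for $r\ge\sqrt3$. Then for every $N$
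\[
 \min_{\sharp X=N}\calE_V(X)=-\bigl\lfloor3N-\sqrt{12N-3}\bigr\rfloor,
\]
and the minimizers are exactly the Heitmann-Radin minimizers. In particular, each of them is congruent to a subset of $\calL$.
\end{theorem}
\begin{proof}
Let $k=\max\{C_1+1,\,18\eps^{-2}\}$. Heitmann-Radin minimizers are congruent to subsets of $\calL$, so they have $\calE_V=-H(N)$. We show by induction on $N$ that every other configuration has larger energy. The case $N=1$ is trivial.

Suppose first that some distance in $X$ is below $1-\eps$. Choose $x\in X$ with the largest number $m\ge1$ of other particles at distance $<1-\eps$. The annulus $1-\eps\le|y-x|\le1+\eps$ splits into eight sectors of diameter $<1-\eps$, each containing at most $m+1\le2m$ particles. We have $V\ge17$ below $1-\eps$, $V\ge0$ above $1+\eps$, and $V\ge-1$ everywhere. So the interactions of $x$ sum to at least $17m-16m>0$, and
\[
 \calE_V(X)>\calE_V(X\setminus\{x\})\ge-H(N-1)\ge-H(N).
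\]

If all distances are $\ge1-\eps$, let $E$ consist of the pairs at distance $\le1+k^{-1/2}$. By Proposition \ref{P:harborth},
\[
 \calE_V(X)\ge-\sharp E+kQ\ge-H(N)+Q .
\]
Thus $\calE_V(X)\le-H(N)$ forces $Q=0$ and $\sharp E=H(N)$. This says that $X$ is a Heitmann-Radin minimizer.
\end{proof}

Since the minimizers coincide, the hexagonal limit shape \cite{AFS} and the $N^{3/4}$ law for the deviations from it \cite{Schmidt} hold for all these potentials.

\section{Flat wells and twin boundaries}
Let $H_\delta(N)$ be the largest number of pairs at distance $\le1+\delta$ among $N$ points with mutual distances $\ge1-\delta$. Put
\[
 c_*=(2\pi\sqrt3)^{1/2}=3.298\ldots<\sqrt{12}=3.464\ldots
\]

\begin{theorem}\label{T:flat} (Narrow wells need not crystallize) Let $0<\delta\le\eps$.\\
a) We have
\[
 \frac{1-\delta}{1+\delta}\,c_*\le\liminf_{N\to\infty}\frac{3N-H_\delta(N)}{\sqrt N}\le\limsup_{N\to\infty}\frac{3N-H_\delta(N)}{\sqrt N}\le c_* .
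\]
b) There is a potential $V$ which is $+\infty$ on $(0,1-\delta]$, smooth on $(1-\delta,\infty)$ and zero on $[1+\delta,\infty)$, has the unique minimum $V(1)=-1$, and satisfies
\[
 \min_{\sharp X=N}\calE_V(X)\le-3N+(c_*+o(1))\sqrt N .
\]
For all large $N$, the graph of interacting pairs of a minimizer is not even isomorphic to a subgraph of the nearest-neighbour graph of $\calL$.
\end{theorem}

Two mirror-image crystals fit together perfectly along a lattice row. We shall join them along a curve which follows lattice rows nearly everywhere and yet is almost straight at every scale. The curve comes from a stopped random walk, in the spirit of Kahane's construction of Zygmund functions \cite{Kahane}. Write
\[
 [h]=\sup_{x\in\R,\,t>0}\frac{|h(x+t)+h(x-t)-2h(x)|}t .
\]

\begin{lemma}\label{L:profile}
Let $a_-<0<a_+$, let $\sigma,\eta>0$, and let $I$ be a bounded open interval. There are functions $h\in C_c^\infty(I)$ of arbitrarily small supremum norm such that $a_-\le h'\le a_+$, $[h]<3\sigma$, and $h'\in\{a_-,a_+\}$ on finitely many disjoint closed intervals of total length $>|I|-\eta$.
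\end{lemma}
\begin{proof}
Start with $h=0$ on the single interval $I$, and repeat the following step. On each current interval where $h$ is affine with slope $a\in(a_-,a_+)$, put $v=\min\{\sigma,a-a_-,a_+-a\}$. Add a smooth sawtooth which is compactly supported in that interval, has slope at most $v$ in modulus, and has slope exactly $+v$, respectively $-v$, on finitely many subintervals covering nearly half of it each. These subintervals replace the old interval.

By using fine teeth we can make the total increment $w$ as small as we like in the supremum norm. Since the old $h$ is smooth, its quotient in $[h]$ is below $\sigma/2$ for $t$ below some $t_0>0$. The quotient of $w$ is at most $2\sigma$ for all $t$, and at most $4\|w\|_\infty/t_0$ for $t\ge t_0$. So the strict bound $[h]<3\sigma$ can be preserved.

Up to an arbitrarily small loss of measure in each step, the slope at a random point performs the symmetric walk $a\mapsto a\pm v$, absorbed at $a_\pm$. From any state, $m=\lceil(a_+-a_-)/\sigma\rceil$ moves towards the nearer endpoint suffice for absorption. So the walk survives $jm$ steps with probability at most $(1-2^{-m})^j$, and finitely many steps give the result.
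\end{proof}

Identify $\R^2$ with $\mathbb C$. The next lemma uses an extension of Beurling-Ahlfors type \cite{BA,Semmes}.

\begin{lemma}\label{L:reflect}
Let $\sigma>0$ be sufficiently small and $\tau>0$. Let $h\in C^\infty_c(x_-,x_+)$ satisfy $|h'|\le3/4$, $[h]\le3\sigma$ and $|h|\le\sigma\tau$. Then there is a $(1+C\sigma)$-bi-Lipschitz diffeomorphism $\Psi$ of the plane which is the identity outside $[x_--\tau,x_++\tau]\times[-\tau,\tau]$ and satisfies
\[
 \Psi(x-ih(x))=x+ih(x)\qquad(x\in\R).
\]
\end{lemma}
\begin{proof}
Let $h_t(x)=\int h(x+ty)\varphi(y)\,dy$, where $\varphi\ge0$ is an even mollifier supported in $[-1,1]$. On $[x-|t|,x+|t|]$ the function $h$ differs from its affine interpolant by at most $[h]\,|t|$. To see this, take the second difference centred at a point of largest deviation and reaching to the nearer endpoint. For $t\ne0$, each of $\partial_th_t$, $th_t''$ and $t\partial_th_t'$ has the form $t^{-1}\int h(x+ty)\kappa(y)\,dy$, with a fixed kernel $\kappa$ on $[-1,1]$ which annihilates affine functions. So all three are $O(\sigma)$. Also $|h_t|+|th_t'|\le C\sigma\tau$.

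Take a smooth cutoff $0\le\lambda\le1$, supported in $(-\tau,\tau)$, with $\lambda(0)=1$ and $|\lambda'|\le C/\tau$. Define
\[
 \Phi_\pm(x+it)=x+it\pm\lambda(t)\bigl(ih_t(x)-th_t'(x)\bigr).
\]
Up to an error $O(\sigma)$, the differential $D\Phi_\pm$ is multiplication by the complex number $1\pm i\lambda h_t'$. It differs from the identity by at most $3/4+C\sigma\le7/8$, so $\Phi_\pm$ are diffeomorphisms of the plane. The two complex numbers have equal modulus. Hence the differential of $\Psi=\Phi_+\circ\Phi_-^{-1}$ is everywhere within $C\sigma$ of a rotation, and both $\Psi$ and $\Psi^{-1}$ are $(1+C\sigma)$-Lipschitz. The other assertions follow from the formula for $\Phi_\pm$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:flat}]
{\bf Step 1: A polycrystal.} Fix $n\ge30$ and small $\sigma,\eta>0$. Let $\Pi$ be the regular $n$-gon whose vertices are the $n$-th roots of unity. Let $\calL^\pm$ be the unit triangular lattice through $0$ having a row parallel to the side $[1,e^{\pm2\pi i/n}]$. Then $\calL^+=\overline{\calL^-}=e^{2\pi i/n}\calL^-$. The other two row directions of $\calL^-$ have slopes $a_\pm=\tan(\pm\frac\pi6-\frac\pi n)$, and $|a_\pm|<3/4$.

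Choose $\tau\le\eta$ so small that the $n$ rotated copies of $[\eta,1-\eta]\times[-\tau,\tau]$ are disjoint and lie in the interior of $\Pi$. Take $h$ from Lemma \ref{L:profile} with $I=(2\eta,1-2\eta)$ and $|h|<\sigma\tau$. Let $\Gamma$ be its graph over $[0,1]$. Call the finitely many segments of slope $a_\pm$ given by the lemma \emph{good}, and the rest of $\Gamma$ \emph{bad}. The bad part consists of finitely many arcs of total length $\le C\eta$.

By a $C^1$-small change of $h$ which is constant on each good interval, we arrange that the intercept of each good segment is a rational multiple of the vertical spacing of the rows parallel to it. The hypotheses of Lemma \ref{L:reflect} remain valid, and we let $\Psi$ be the resulting map. For all multiples $R$ of a suitable integer, every good segment now lies on a row of $R^{-1}\calL^-$. Below, $R\to\infty$ through these multiples, and the terms $O(\cdot)$ may depend on all earlier choices.

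The $n$ rotated copies of $\Gamma$ cut $\Pi$ into $n$ congruent closed regions. In the region just above $\Gamma$, take the points of $\Psi(R^{-1}\calL^+)$. Fill the other regions by rotation. Along the good segments of $\Gamma$, the points on the lower side are then those of the undeformed lattice $R^{-1}\calL^-$.

{\bf Step 2: No bonds are lost along good segments.} Let $z$ be a point of a good segment $S$ at distance $\ge9/R$ from the bad part. For large $R$, the disc $B(z,5/R)$ meets the $n$ curves only in $S$. Let $\varrho$ be the reflection in the line of $S$; it preserves $R^{-1}\calL^-$. On this disc define
\[
 \Theta(w)=w\ \mbox{ below }S,\qquad \Theta(w)=\Psi\bigl(\overline{\varrho(w)}\bigr)\ \mbox{ above }S .
\]
The isometry $w\mapsto\overline{\varrho(w)}$ takes $R^{-1}\calL^-$ to $R^{-1}\calL^+$, and the upper side of $S$ to the upper side of the graph of $-h$. The map $\Psi$ takes the latter to the upper side of the graph of $h$. On $S$ both formulas give the identity. Thus $\Theta$ is $(1+C\sigma)$-bi-Lipschitz, as one sees by splitting straight segments where they cross $S$. In $B(z,4/R)$, our configuration is the image under $\Theta$ of the perfect lattice $R^{-1}\calL^-$.

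{\bf Step 3: Counting.} Delete all points within $10/R$ of the bad parts of the $n$ curves, and magnify by $R$. By Step 2, all remaining distances are $\ge1-C\sigma$. At most $Cn\eta R+O(1)$ points lie within distance $20$ of the bad parts. Every other point has six neighbours at distance $\le1+C\sigma$, except that those in the outermost row along each side of $R\Pi$ have four. Hence the numbers $N_R$ of points and $b_R$ of neighbouring pairs satisfy
\[
 3N_R-b_R\le\bigl(\operatorname{Per}\Pi+Cn\eta\bigr)R+O(1),\qquad N_R=\gamma R^2+O(R),
\]
with a constant $\gamma\ge(1-C\sigma)\frac2{\sqrt3}|\Pi|$. Any large $N$ exceeds some $N_R$ by $O(\sqrt N)$. We add the missing particles as a distant Heitmann-Radin cluster, which increases the left side of the first inequality by $O(N^{1/4})$. Finally, $(\operatorname{Per}\Pi)^2/|\Pi|\to4\pi$ as $n\to\infty$. Choosing $n$ large and then $\sigma,\eta$ small proves the upper bound in a).

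For the lower bound, consider the graph of pairs at distance $\le1+\delta$, and let $D=3N-\sharp E$. If it is connected, Euler's formula shows that its outer boundary walk has at most $D$ edges and encloses at least $2N-2D$ triangular faces. The euclidean isoperimetric inequality gives
\[
 N\le D+\Bigl(\frac{1+\delta}{1-\delta}\Bigr)^2\frac{D^2}{c_*^2}.
\]
The right side is superadditive in $D$, so this also holds for disconnected graphs.

{\bf Step 4: The potential.} By a) and a diagonal argument, there are numbers $\delta_N\downarrow0$ and $N$-point configurations $X_N$ with mutual distances $\ge1-\delta_N$ and at least $3N-(c_*+o(1))\sqrt N$ pairs at distance $\le1+\delta_N$. Choose $V$ smooth on $(1-\delta,\infty)$, decreasing strictly from $+\infty$ to $-1$ on $(1-\delta,1]$, increasing strictly to $0$ on $[1,1+\delta]$, and zero beyond. Take it so flat at $1$ that $V\le-1+1/N$ on $[1-\delta_N,1+\delta_N]$ for all large $N$. Then $\calE_V(X_N)\le-3N+(c_*+o(1))\sqrt N$. Minimizers exist, since $V$ is lower semicontinuous and has finite range. As $V\ge-1$ and $c_*<\sqrt{12}$, for large $N$ they have more than $H(N)$ interacting pairs. No $N$-vertex subgraph of the lattice has that many edges.
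\end{proof}

\section{The surface energy of steep Lennard-Jones clusters}
For a potential $W$ write $\Sigma W(r)=\sum_{\xi\in\calL\setminus\{0\}}W(r|\xi|)$. We use Theil's theorem \cite[Theorem 1.1]{Theil}: \emph{there is an $\alpha\in(0,1/3)$ such that $N^{-1}\inf_{\sharp X=N}\calE_W(X)\to-3$ for every potential $W$ which is $C^2$ on $(1-\alpha,\infty)$, vanishes at infinity, is normalized by $\min\Sigma W=\Sigma W(1)=-6$, and satisfies}
\begin{equation}\label{theil}
\begin{aligned}
 &W\ge1/\alpha\ \mbox{ on }[0,1-\alpha], && W''\ge1\ \mbox{ on }(1-\alpha,1+\alpha),\\
 &W\ge-\alpha\ \mbox{ on }[1+\alpha,\tfrac43], && |W''(r)|\le\alpha r^{-7}\ \mbox{ on }(\tfrac43,\infty).
\end{aligned}
\end{equation}
The ground state energy is subadditive in $N$. So for such $W$ we have $\calE_W(X)\ge-3N$ for every configuration.

Let $\zeta(p)=\sum_{\xi\in\calL\setminus\{0\}}|\xi|^{-p}=6+O(3^{-p/2})$. The Lennard-Jones energy per particle of the best dilate of $\calL$ is $e_p=-\zeta(p)^2/(2\zeta(2p))$.

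\begin{theorem}\label{T:LJ}
As $p\to\infty$, uniformly in $N\ge1$,
\[
 \inf_{\sharp X=N}\calE_{V_{p,2p}}(X)=Ne_p+(1+o(1))\bigl\lceil\sqrt{12N-3}\,\bigr\rceil .
\]
\end{theorem}
\begin{proof}
After a dilation and multiplication by $3/|e_p|=1+o(1)$, the potential becomes
\[
 U(r)=\frac6{\zeta(2p)}r^{-2p}-\frac{12}{\zeta(p)}r^{-p},\qquad \Sigma U(r)=6(r^{-2p}-2r^{-p}).
\]
We must show that $\inf\calE_U+3N=(1+o(1))\lceil g(N)\rceil$.

For a Heitmann-Radin minimizer $X\subset\calL$ we have
\[
 \calE_U(X)+3N=-\frac12\sum_{\xi\in\calL\setminus\{0\}}U(|\xi|)\,\sharp\{x\in X:x+\xi\notin X\}.
\]
The six cardinalities with $|\xi|=1$ sum to $2\lceil g(N)\rceil$. Following a lattice path from $0$ to $\xi$ shows that each of the others is at most $C|\xi|\lceil g(N)\rceil$. This proves the upper bound.

For the lower bound, fix $\eta\in(0,1)$. For large $p$ we construct a potential $W$ as in Theil's theorem with
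\begin{equation}\label{split}
 U\ge(1-\eta)V_k+\eta W .
\end{equation}
Theorem \ref{T:main} then gives $\calE_U\ge-3N+(1-\eta)\lceil g(N)\rceil$, as required.

Fix a smooth $W_0$ on $[0,\infty)$ with unique minimum $W_0(1)=-1$ which is negative on $[1,\frac43)$, vanishes on $[\frac43,\infty)$, satisfies the first three conditions in \eqref{theil} with a positive margin, and exceeds a large constant on $[0,0.8]$. Fix a smooth $\lambda$ with $\lambda=0$ on $[0,1.2]$ and $\lambda=1$ on $[1.3,\infty)$. Put
\[
 S=\lambda U+(1-\lambda)\bigl(U(1)+1+U'(1)(r-1)\bigr),\qquad W=W_0+S/\eta .
\]
As $p\to\infty$, $(1+r)^7(|S|+|S''|)\to0$ uniformly, so $W$ satisfies \eqref{theil}.

We check the normalization. For $r\ge0.8$ we have $\Sigma W=6W_0+\Sigma S/\eta$, where $\Sigma S$ and $(\Sigma S)''$ tend to zero uniformly. Also $\Sigma S(1)=\Sigma U(1)+6=0$ and $(\Sigma S)'(1)=(\Sigma U)'(1)=0$. So in this range the minimum is $\Sigma W(1)=-6$. For $r<0.8$, at least $r^{-2}/C$ terms of $\Sigma W(r)$ have $r|\xi|\le0.8$, while the negative terms sum to at least $-Cr^{-2}$. So $\Sigma W(r)>0$ if the constant above is large enough.

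Finally, \eqref{split} reads $U-S\ge W_1$, where $W_1=(1-\eta)V_k+\eta W_0$ does not depend on $p$. There are $c,c'>0$ such that $W_1+1\le c'(r-1)^2$ on $[0,1.2]$ and $W_1\le-c$ on $[1,1.3]$. On $[1.3,\infty)$ we have $U-S=0\ge W_1$, and on $[1.2,1.3]$ we have $U-S\to0$ uniformly. On $(0,1.2]$,
\[
 U-S+1=U(r)-U(1)-U'(1)(r-1).
\]
For $r\le1$ this is at least $\frac12p^2(r-1)^2$, because $U''\ge p^2$ there. For $1\le r\le1.2$ it equals $(1-r^{-p})^2+o(1)(r-1)^2$, because $U-V_{p,2p}\to0$ in $C^2[1,1.2]$. For large $p$ the last expression is at least $\min\{c'(r-1)^2,1-c\}$. This proves \eqref{split}.
\end{proof}

\section{Concluding remarks}
Theorems \ref{T:main} and \ref{T:flat} show that finite crystallization near the sticky disc depends on the shape of the well at its bottom, and not on its width alone. We have not located the threshold between quadratic and very flat wells. We have also not computed $k$. Our wells are much narrower than the affine ones of \cite{Radin,DD}, so those results are not contained in ours. For the untruncated Lennard-Jones potential, Theorem \ref{T:LJ} concerns the energy only, and we do not prove that its minimizers are free of defects.

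\begin{thebibliography}{99}
\bibitem{AFS} Y. Au Yeung, G. Friesecke, B. Schmidt, Minimizing atomic configurations of short range pair potentials in two dimensions: crystallization in the Wulff shape, \emph{Calc. Var. Partial Differential Equations} \textbf{44} (2012), 81--100.

\bibitem{BA} A. Beurling, L. Ahlfors, The boundary correspondence under quasiconformal mappings, \emph{Acta Math.} \textbf{96} (1956), 125--142.

\bibitem{Busemann} H. Busemann, The isoperimetric problem in the Minkowski plane, \emph{Amer. J. Math.} \textbf{69} (1947), 863--871.

\bibitem{CK} P.B. Callahan, S.R. Kosaraju, A decomposition of multidimensional point sets with applications to $k$-nearest-neighbors and $n$-body potential fields, \emph{J. ACM} \textbf{42} (1995), 67--90.

\bibitem{DD} G. Del Nin, L. De Luca, A crystallization result in two dimensions for a soft disc affine potential, arXiv:2305.06449.

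\bibitem{DF} L. De Luca, G. Friesecke, Crystallization in two dimensions and a discrete Gauss-Bonnet theorem, arXiv:1605.00034.

\bibitem{Harborth} H. Harborth, L\"osung zu Problem 664A, \emph{Elem. Math.} \textbf{29} (1974), 14--15.

\bibitem{HR} R.C. Heitmann, C. Radin, The ground state for sticky disks, \emph{J. Stat. Phys.} \textbf{22} (1980), 281--287.

\bibitem{Kahane} J.-P. Kahane, Trois notes sur les ensembles parfaits lin\'eaires, \emph{Enseign. Math.} \textbf{15} (1969), 185--192.

\bibitem{LS} J. Lavoll\'ee, K. Swanepoel, A tight bound for the number of edges of matchstick graphs, arXiv:2209.09800.

\bibitem{Radin} C. Radin, The ground state for soft disks, \emph{J. Stat. Phys.} \textbf{26} (1981), 365--373.

\bibitem{Schmidt} B. Schmidt, Ground states of the 2D sticky disc model: fine properties and $N^{3/4}$ law for the deviation from the asymptotic Wulff shape, \emph{J. Stat. Phys.} \textbf{153} (2013), 727--738.

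\bibitem{Semmes} S. Semmes, Quasiconformal mappings and chord-arc curves, \emph{Trans. Amer. Math. Soc.} \textbf{306} (1988), 233--263.

\bibitem{Theil} F. Theil, A proof of crystallization in two dimensions, \emph{Comm. Math. Phys.} \textbf{262} (2006), 209--236.
\end{thebibliography}
\end{document}
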